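\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\title{How large is the giant component of a random graph with a fixed degree sequence?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G(\cD)$ be a uniformly random simple graph with degree sequence $\cD=(d_1,\dots,d_n)$, and let $M$ be the sum of the degrees other than $2$. Joos, Perarnau, Rautenbach and Reed showed that a ratio $R/M$ decides whether $G(\cD)$ has a giant component, and asked how large that component is. We answer this for every degree sequence. The largest component has $\rho(\cD)n$ vertices up to an expected error $O(nM^{-c})$, where $\rho(\cD)$ is given by an explicit system of equations. This value can differ from the Molloy--Reed formula when vertices of high degree meet many edges. We deduce that, as $M\to\infty$, the largest component contains a proportion between $R/M-o(1)$ and $\sqrt{8R/M}+o(1)$ of the vertices. Both constants are optimal. For fixed degrees other than $2$, we find the limiting distribution of the component orders.
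\end{abstract}

\section{Introduction}

Many real networks contain hubs: a few vertices which together meet a sizeable share of the edges. A standard model that allows for them is $G(\cD)$, the uniformly random simple graph on $\{1,\dots,n\}$ in which each vertex $v$ has a prescribed degree $d_v$. Throughout, $\cD=(d_1,\dots,d_n)$ is feasible (such a graph exists) and $1\le d_1\le\dots\le d_n$. We write $m$ for the number of edges, $n_k$ for the number of vertices of degree $k$, and $L_1\ge L_2\ge\cdots$ for the orders of the components. A \emph{leaf} is a vertex of degree $1$.

Let $j_\cD$ be the least $j$ with $\sum_{v\le j}d_v(d_v-2)>0$, or $n$ if there is none, and put
\[
R=\sum_{v\ge j_\cD}d_v,\qquad M=\sum_{v:\,d_v\ne2}d_v .
\]
Joos, Perarnau, Rautenbach and Reed~\cite{JPRR} proved the following, assuming only that $M\to\infty$. If $R/M\to0$, then $L_1=o(n)$ with high probability. If $R\ge\eps M$, then $L_1\ge\gamma n$ with high probability, for some $\gamma=\gamma(\eps)>0$. They left open the asymptotic value of $L_1$ and the dependence of $\gamma$ on $\eps$. In this paper we determine both.

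\subsection{The Molloy--Reed Formula}

Suppose that following an edge leads to the vertex $v$ with probability $d_v/2m$. A branching process approximation then predicts that $L_1\approx\rho_0n$, where
\[
g(z)=\sum_v z^{d_v},\qquad \xi_0=\min\{z\in[0,1]:g'(z)=2mz\},\qquad \rho_0=1-\frac{g(\xi_0)}n .
\]
Molloy and Reed~\cite{MR98} confirmed this under regularity conditions on $\cD$.

In general the prediction is wrong. The degree sequence of a star has $\rho_0\to1/2$. For a less degenerate example, take $k$ vertices of degree $k$ and $k^2+2$ leaves. Again $\rho_0\to1/2$, but we shall see that $L_1/n$ tends to $0.5698\ldots$, the real root of $\rho^3-\rho^2+2\rho=1$. Two vertices of high degree can be joined only once, so such vertices send more edges to the rest of the graph than the heuristic allows.

\subsection{Our Refinement}

Put $\Delta=n^{1/5}$. A \emph{hub} is a vertex of degree greater than $\Delta$. Let $H$ be the set of hubs, $M_H$ the sum of their degrees, and $W$ the set of all other vertices. Given positive numbers $t$ and $(x_u)_{u\in H}$, define $a_0,a_1,\dots$ by
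\[
\sum_{k\ge0}a_kz^k=e^{tz}\prod_{u\in H}(1+x_uz).
\]
Define $a_k^u$ in the same way, but omitting the factor $1+x_uz$. Consider the equations
\begin{align}
t&=\sum_{v\in W}\frac{a_{d_v-1}}{a_{d_v}},\label{eq:t}\\
d_u&=\sum_{v\in W}\frac{x_ua^u_{d_v-1}}{a_{d_v}}+\sum_{w\in H\setminus\{u\}}\frac{x_ux_w}{1+x_ux_w}\qquad(u\in H).\label{eq:x}
\end{align}
If $n_1\ge1$, they have at most one positive solution (Lemma~\ref{lem:solve}). If $n_1=0$, or if there is no positive solution, set $\rho(\cD)=1$. Otherwise set
\[
q_k=\frac{t^k}{k!\,a_k},\qquad F(z)=\sum_{v\in W}q_{d_v}z^{d_v},\qquad \xi=\min\{z\in[0,1]:F'(z)=t^2z\},
\]
and
\[
\rho=\rho(\cD)=1-\frac{F(\xi)}n .
\]
Informally, $x_u$ measures how attractive the hub $u$ is, $q_k$ is the chance that a vertex of degree $k$ avoids all hubs, and $t^2/2$ is the number of edges inside $W$. When there are no hubs, $t^2=2m$, every $q_k$ equals $1$, and $\rho=\rho_0$.

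\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every feasible degree sequence with $M>0$,
\begin{equation}\label{eq:main}
\bE\,|L_1-\rho(\cD)n|+\bE L_2=O(nM^{-c}).
\end{equation}
\end{theorem}

Here and below, implicit constants are absolute. Our second result locates $\rho$ in terms of $R/M$. For $0\le\eps\le1$ let
\[
\Gamma(\eps)=\frac{2\sqrt{2\eps-\eps^2}}{1+\sqrt{2\eps-\eps^2}},
\]
so that $\Gamma(\eps)\sim\sqrt{8\eps}$ as $\eps\to0$.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c>0$ such that, for every feasible degree sequence with $M>0$,
\begin{enumerate}[(a)]
\item $\rho\ge R/M-O(M^{-c})$,
\item $\rho\le\sqrt{8R/M}+O(M^{-c})$, and
\item $\rho\le\Gamma(R/M)+O(M^{-c})$ if $R/M\le1/12$.
\end{enumerate}
For every $\eps\in(0,1)$ there are degree sequences with $M\to\infty$ and $R/M\to\eps$ for which $\rho\to\eps$, and others for which $\rho\to\Gamma(\eps)$.
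\end{theorem}

Together these give the two main theorems of~\cite{JPRR} with optimal constants.

\begin{corollary}
If $M\to\infty$, then with high probability
\[
\big(R/M-o(1)\big)n\le L_1\le\big(\sqrt{8R/M}+o(1)\big)n .
\]
\end{corollary}

\subsection{The Special Role of Vertices of Degree 2}

Theorem~\ref{thm:main} says nothing when $M$ is bounded. This is unavoidable, because $L_1/n$ is then not concentrated~\cite[Theorem 6]{JPRR}. The next result gives its limit in that range.

\begin{theorem}\label{thm:bounded}
Fix the degrees other than $2$, and let $n\to\infty$. Take three independent objects: the configuration multigraph $\cK$ on the fixed degrees, with edges labelled $1,\dots,M/2$; a Dirichlet vector $(Y_0,\dots,Y_{M/2})$ with parameters $(\frac12,1,\dots,1)$; and a Poisson--Dirichlet sequence $(P_i)$ with parameter $\frac12$. Then $(L_1/n,L_2/n,\dots)$ converges in distribution, in the product topology, to the decreasing rearrangement of the numbers
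\[
Y_0P_i\quad(i\ge1)\qquad\text{and}\qquad\sum_{e\in E(\cC)}Y_e\quad(\cC\text{ a component of }\cK).
\]
\end{theorem}

\subsection{Previous Results}

Molloy and Reed located the threshold for a giant component in~\cite{MR95} and found its order in~\cite{MR98}. Janson and Luczak~\cite{JL} weakened the hypotheses. The most general law of large numbers for $G(\cD)$ that we know of is due to Bollob\'as and Riordan~\cite{BR}. It requires the degree of a random vertex to converge, in distribution and in mean, to a limit $D$ with $\bE D<\infty$ and $\bP[D\ge3]>0$. Then $M_H=o(n)$, and the Molloy--Reed formula is correct. They point out that convergence of the mean cannot be dropped. Under moment conditions, finer results near the threshold appear in~\cite{HM,HJL}. Federico~\cite{Fed} treats the configuration model when almost all degrees are $2$.

For arbitrary degree sequences, Addario-Berry, Reed and Yap~\cite{ARY} recently proved that the giant component is unique whenever it exists. In that case their bound on $L_2$ is much stronger than the one in~\eqref{eq:main}. Their theorems do not determine $L_1$.

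The last term of~\eqref{eq:x} comes from the maximum entropy model of Chatterjee, Diaconis and Sly~\cite{CDS} and Barvinok and Hartigan~\cite{BH}. Those papers concern dense graphs. Mehrdad~\cite{Meh} compares that model with $G(\cD)$ when the average degree grows somewhat faster than $\log n$, a range in which $L_1=n-o(n)$.

We borrow several methods. The exploration in Lemma~\ref{lem:kernel} is that of~\cite{JL}. Counting small components, and passing to simple graphs by exponential concentration, follows~\cite{BR}; see also~\cite{vdH}. Lemma~\ref{lem:dense} sharpens a switching argument of~\cite{JPRR}, and suppressing vertices of degree $2$ is also used there. Lemma~\ref{lem:mono} combines the Heilmann--Lieb theorem with a gadget in the style of Tutte~\cite{Tut}; compare Wagner~\cite{Wag}. The monotonicity behind Lemma~\ref{lem:solve} is familiar from the cavity method, as in Salez~\cite{Sal}.

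\subsection{Future Directions}

Our value of $c$ is very small, and we do not determine the best exponent in~\eqref{eq:main}. Critical sequences show that it is at most $1/3$~\cite{HM}. We also do not find the largest possible $\rho$ for every value of $R/M$ above $1/12$. The bound $\Gamma$ does not persist throughout, as a star has $R/M=1/2$ and $\rho=1$.

\section{A Proof Sketch}

\subsection{The Approach}

We may assume that $M$, and hence $n\ge\sqrt M$, exceeds any given constant. Put
\[
\alpha=10^{-4},\qquad A=n^{\alpha}\ge M^{\alpha/2}.
\]
If $M\ge nA$, then Lemmas~\ref{lem:dense} and~\ref{lem:zeta}(c) give $\bE[n-L_1]=O(n/A)$ and $1-\rho=O(1/A)$. Since $L_2\le n-L_1$, this proves~\eqref{eq:main}. So Theorem~\ref{thm:main} reduces to the following two statements.

\begin{theorem}\label{thm:light}
The bound~\eqref{eq:main} holds if $M\le n/A$, and also if $M\le nA$ and $M_H\le n/A^{24}$.
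\end{theorem}

\begin{theorem}\label{thm:heavy}
The bound~\eqref{eq:main} holds if $M\le nA$ and $M_H>n/A^{24}$.
\end{theorem}

For Theorem~\ref{thm:light} we show that $G(\cD)$ behaves like the configuration model and that $\rho\approx\rho_0$. For Theorem~\ref{thm:heavy}, a switching shows that the hubs gather almost all large components into one. It then suffices to count the vertices in small components.

\subsection{Exposing the Hubs}\label{sec:expose}

Let $\cH$ be the set of edges of $G(\cD)$ that meet $H$. For $v\in W$, let $r_v$ be the number of neighbours of $v$ in $W$. Put
\[
\Lambda=\sum_{v\in W}r_v,\qquad U=\{v\in W:r_v=d_v\},\qquad f(z)=\sum_{v\in U}z^{d_v}=\sum_kf_kz^k .
\]
All of these are determined by $\cH$. Given $\cH$, the graph on $W$ is uniform with degrees $(r_v)$.

The main step is to show that $(f,\Lambda)$ is close to $(F,t^2)$. We do this by comparing $\cH$ with a product measure, using the leaves to correct the degrees of the hubs. This works when the equations predict many isolated edges. Otherwise we append leaves until they do, and use the fact that appending leaves cannot decrease the expected number of isolated edges.

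\subsection{Tools}

Let $r=(r_v)$ have even sum $\Lambda$. The \emph{configuration multigraph} $G^*(r)$ is obtained by giving each $v$ a set of $r_v$ half-edges and pairing all half-edges uniformly at random. Let $\sigma(r)$ be the probability that it is simple. Conditioned on that event it is uniform, and there are $\sigma(r)(\Lambda-1)!!/\prod_vr_v!$ simple graphs with degrees $r$.

McKay~\cite{McK} proved that if $\max r_v=o(\Lambda^{1/4})$, then $\sigma(r)=\exp(-\lambda-\lambda^2+o(1))$, where $\lambda=\sum_v r_v(r_v-1)/2\Lambda$. In particular,
\begin{equation}\label{eq:mckay}
\sigma(r)\ge e^{-\Delta^2}\qquad\text{if }\max r_v\le\Delta\text{ and }\Lambda\ge n^{0.9}.
\end{equation}
If a function $Y$ of the pairing changes by at most $C$ whenever two pairs exchange partners, then by Azuma's inequality (see~\cite[Section 2]{BR})
\begin{equation}\label{eq:azuma}
\bP[|Y-\bE Y|\ge w]\le2\exp\big(-w^2/(2C^2\Lambda)\big).
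\end{equation}
Finally, give the edges of a finite graph nonnegative weights, and give each matching the product of the weights of its edges. Heilmann and Lieb~\cite{HL} proved that the polynomial which counts weighted matchings by their size has only real zeros.

\section{Switching}

To \emph{switch} on the oriented edges $ab$ and $cd$ is to replace them by $ac$ and $bd$. Each proof in this section counts switchings in two ways.

\begin{lemma}\label{lem:dense}
$\bE[n-L_1]\le4n^2/m$.
\end{lemma}
\begin{proof}
A graph has at least $2m(n-L_1)$ ordered pairs of oriented edges $ab,cd$ lying in different components. Switching on such a pair gives a simple graph $G'$. In $G'-ac-bd$, the vertex $a$ is separated from $c$, and $b$ from $d$. So a fixed spanning forest of $G'$ contains one of $ac,bd$, and once that edge is deleted the other is a bridge. Hence each $G'$ arises at most $2(2n)^2$ times.
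\end{proof}

\begin{lemma}\label{lem:merge}
Let $K\ge1$. Set aside one component with the most edges, and let $Z$ be the number of edges in the remaining components that have more than $K$ edges. Then
\[
M_H\,\bE Z\le8m\big(|H|+m/K\big).
\]
\end{lemma}
\begin{proof}
Choose an oriented edge $ua$ with $u\in H$. Then choose an edge $bc$ in a component that has more than $K$ edges and does not contain $u$. Orient $bc$ so that, after its deletion, the component of $b$ has at least $K/2$ edges. There are at least $M_HZ$ choices. Switching gives a simple graph $G'$. In $G'-ac$, the edge $ub$ is a bridge with $u\in H$ and with at least $K/2$ edges on the side of $b$.

Fix $G'$ and the oriented edge $ac$; there are $2m$ choices for the latter. Delete all bridges of $G'-ac$ of the kind just described. The resulting pieces are the nodes of a forest whose edges are these bridges. At most $|H|$ pieces contain a hub. Among the other pieces, let $i$ have degree at least $2$ in the forest and let $j$ have degree $1$. Each of these $j$ pieces has at least $K/2$ edges, so $j\le2m/K$. Every bridge has a hub as an end, so the number of bridges lies between $2i+j$ and $|H|+i+j$. Thus $i\le|H|$, and there are at most $2|H|+2m/K$ bridges. Each has two orientations.
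\end{proof}

Let $I$ be the number of isolated edges of $G(\cD)$. Recall that $f_1$ counts the leaves whose neighbour is in $W$.

\begin{lemma}\label{lem:leaves}
We have
\begin{enumerate}[(a)]
\item $\bE f_1\le2\Delta^2+4\sqrt{m\,\bE I}$, and
\item $(\Lambda-2)\,\bE[2I\mid\cH]\le f_1^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $N=f_1-2I$ leaves whose neighbour is a non-leaf in $W$. At least $N(N-2\Delta^2)$ ordered pairs $(a,c)$ of them have neighbours $b,d$ that are distinct and non-adjacent. Switching on $ab,cd$ makes $ac$ an isolated edge. The switching is determined by the new graph and the oriented edges $ac,bd$, so $\bE[N(N-2\Delta^2)]\le4m\,\bE I$. By Jensen's inequality, $\bE N\le2\Delta^2+2\sqrt{m\,\bE I}$. As $I\le m$, part (a) follows.

For (b), switch on an oriented isolated edge $ab$ and any other oriented edge inside $W$. There are $2I(\Lambda-2)$ choices, and each gives a simple graph with the same $\cH$. The switching is determined by the new graph and the pair $(a,b)$, and both $a$ and $b$ are counted by $f_1$.
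\end{proof}

\section{Solving the Equations}

A \emph{profile} is a pair $(f,\Lambda)$, where $f$ is a polynomial with nonnegative coefficients $f_k$ and no constant term, $\Lambda>0$, and $f'(1)\le\Lambda$. Its \emph{root} is the least $\xi\in[0,1]$ with $f'(\xi)=\Lambda\xi$. We write $\mu=\Lambda-2f_2$. For example, $(g,2m)$ has root $\xi_0$ and $\mu=M$.

\begin{lemma}\label{lem:profile}
Let $(f,\Lambda)$ be a profile with root $\xi$.
\begin{enumerate}[(a)]
\item For $0\le z\le\xi$ we have $f'(z)-\Lambda z\ge\frac\mu2(1-z)(\xi-z)$. The reverse inequality holds for $\xi\le z\le1$.
\item Let $(\tilde f,\tilde\Lambda)$ be a profile with root $\tilde\xi$, and let $0<\delta<1$. If $f'(z)-\Lambda z$ and $\tilde f'(z)-\tilde\Lambda z$ differ by less than $\mu\delta^2/2$ throughout $[0,1-\delta]$, then $|\xi-\tilde\xi|\le2\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\mu>0$. For $z<1$ we have $f'(z)-\Lambda z=(1-z)(f_1-h(z))$, where
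\begin{equation}\label{eq:h}
h(z)=\sum_{k\ge3}kf_k(z+\dots+z^{k-2})+(\Lambda-f'(1))\frac z{1-z}.
\end{equation}
The function $h$ is convex, with $h(0)=0$ and $h'(0)=\mu-f_1$. Also $h(\xi)\le f_1$, with equality if $\xi<1$.

If $f_1\ge\mu/2$, then $\xi>0$. Convexity gives $h(z)\le f_1z/\xi$ for $z\le\xi$, and $h(z)\ge f_1z/\xi$ for $\xi\le z<1$. If $f_1<\mu/2$, then $h'>\mu/2>f_1$, so $\xi<1$ and $h(\xi)=f_1$. In both cases (a) follows.

By (a), the function $\tilde f'(z)-\tilde\Lambda z$ is positive for $z\le\xi-\delta$. If $\xi\le1-2\delta$, it is negative at $z=\xi+\delta$. This proves (b).
\end{proof}

For positive $t$ and $(x_u)$, write
\[
X=\sum_{u\in H}x_u,\qquad a_1=t+X,\qquad p=\frac t{a_1},\qquad y=\frac Xt,\qquad \phi(z)=\frac z{1+z},
\]
\[
\nu_k=\frac{a_{k-1}}{a_k},\qquad \nu_k^u=\frac{a^u_{k-1}}{a^u_k},\qquad b_k=t\nu_k .
\]
The sequences $(a_k)$ and $(a^u_k)$ are convolutions of log-concave sequences, and so are log-concave. Since $\partial a_k/\partial t=a_{k-1}$ and $a_k=a_k^u+x_ua_{k-1}^u$, it follows that $\nu_k$ is non-increasing in each of the variables $t,x_u$. It is also homogeneous of degree $-1$. The same holds for $\nu_k^u$.

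For $k\ge1$, choose a random set $S\subseteq H$ with $|S|\le k$ according to
\begin{equation}\label{eq:S}
\bP[S]=\frac{t^{k-|S|}\prod_{u\in S}x_u}{(k-|S|)!\,a_k}.
\end{equation}
Then $\bP[S=\emptyset]=q_k$, $\bE[k-|S|]=b_k$, and $\bP[u\in S]=x_ua^u_{k-1}/a_k=\phi(x_u\nu^u_k)\le x_u\nu_k$. Summing over $u$ gives $k-b_k\le yb_k$. Keeping only the sets with $|S|\le1$ gives $1/q_k\ge1+ky$. Hence, for $k\ge1$,
\begin{equation}\label{eq:basic}
pk\le b_k\le k,\qquad kq_k=b_kq_{k-1},\qquad p^k\le q_k\le\frac1{1+ky}\le p,\qquad1-q_k\le k-b_k .
\end{equation}
For a solution of \eqref{eq:t} and \eqref{eq:x} we therefore have
\begin{equation}\label{eq:sums}
t^2=\sum_{v\in W}b_{d_v}\le2m,\qquad d_u\le x_ua_1,\qquad M_H=\sum_{v\in W}(d_v-b_{d_v})+\sum_{u\ne w}\phi(x_ux_w),
\end{equation}
where the last sum is over ordered pairs of hubs. In particular $(F,t^2)$ is a profile, so $\xi$ is well defined.

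The leaves enter the equations only through $s=n_1/a_1$. Let $W'$ be the set of non-leaves in $W$, and regard $s>0$ as a free parameter in the system
\begin{equation}\label{eq:s}
t=s+\sum_{v\in W'}\nu_{d_v},\qquad d_u=sx_u+\sum_{v\in W'}\phi(x_u\nu^u_{d_v})+\sum_{w\in H\setminus\{u\}}\phi(x_ux_w)\quad(u\in H).
\end{equation}

\begin{lemma}\label{lem:solve}
For each $s>0$ the system~\eqref{eq:s} has a unique positive solution. Let $N(s)$ be the value of $sa_1$ at this solution.
\begin{enumerate}[(a)]
\item The function $N(s)-s^2$ is continuous and non-decreasing, and it lies between $0$ and $s\sqrt{2m}+M_H$.
\item If $n_1\ge1$, the positive solutions of \eqref{eq:t} and \eqref{eq:x} are the solutions of~\eqref{eq:s} with $N(s)=n_1$. So there is at most one.
\item If $n_1\ge1$ and $M_H<|W|$, there is exactly one.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the map that replaces $t$ by the right side of the first equation, and replaces $x_u$ by $d_ux_u$ divided by the right side of the equation for $u$. Since $\nu_k,\nu^u_k\le k/t$, it maps the box
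\[
s\le t\le s+2m/s,\qquad \frac{d_u}{s+2m/s}\le x_u\le\frac{d_u}s
\]
into itself. Brouwer's theorem gives a solution.

Let $(t,x)$ and $(t',x')$ be solutions for parameters $s\le s'$. Let $\lambda$ be the largest of the ratios $t'/t$, $x'_u/x_u$ and their inverses. By monotonicity and homogeneity, each $\nu_k$ and each $\nu_k^u$ changes by a factor in $[1/\lambda,\lambda]$. Suppose that $\lambda>s'/s$.
\begin{itemize}
\item If $x_u'=\lambda x_u$, then the term $sx_u$ strictly increases, and no other term in the equation for $u$ decreases.
\item If $x_u'=x_u/\lambda$, then $sx_u$ strictly decreases, and no other term increases.
\item The first equation gives $t/\lambda<t'<\lambda t$.
\end{itemize}
This is a contradiction, so $\lambda\le s'/s$. Uniqueness and continuity follow. It also follows that $sx_u$ and $s\nu_k$ are non-decreasing in $s$, and hence so is $N(s)-s^2=s(t-s)+sX$. Finally, $t(t-s)\le2m$ gives $t-s\le\sqrt{2m}$, and $sX\le M_H$. This proves (a), and (b) is immediate.

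For (c), suppose that there is no solution. By (a), $N(s)>n_1$ for all $s$. As $s\to0$, the value of $t$ stays bounded, so $\liminf sX\ge n_1$ and $p\to0$. Summing the equations for the hubs and using~\eqref{eq:basic} gives $M_H\ge sX+|W'|(1-p)$. In the limit, $M_H\ge|W|$.
\end{proof}

\begin{lemma}\label{lem:zeta}
Suppose that $n_1\ge1$ and that \eqref{eq:t} and \eqref{eq:x} have a positive solution. Put $\zeta=p\xi$ and $\delta=1-\zeta$. Then $\rho\ge\delta$, and
\begin{enumerate}[(a)]
\item $\zeta^2M_H\le s\sqrt{2m}$,
\item $\displaystyle n_1\ge\zeta\sum_{v:\,d_v\ge3}\frac{d_v(d_v-2)}{1+(d_v-2)\delta}$, and
\item $1-\rho\le2n/(M-n)$ if $M>n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $q_k\xi^k\le\zeta$ for $k\ge1$, we have $\rho\ge\delta$. By~\eqref{eq:basic}, \eqref{eq:sums} and $F'(\xi)=t^2\xi$,
\[
\sum_{v\in W}\frac{b_{d_v}}p\big(q_{d_v-1}\xi^{d_v-1}-\zeta\big)=\frac{t^2}p(\xi-\zeta)=\zeta a_1X\ge\zeta M_H .
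\]
A leaf contributes $\delta$ to the left side, and a vertex of degree $2$ contributes $0$. If $d_v=j+2\ge3$, then $b_{d_v}/p\ge d_v$ and
\[
\frac{q_{j+1}\xi^{j+1}}\zeta=\frac{q_{j+1}}p\,\xi^j\le\frac1{1+j(1-p)}\cdot\frac1{1+j(1-\xi)}\le\frac1{1+j\delta}.
\]
Therefore
\begin{equation}\label{eq:key}
n_1\delta\ge\zeta M_H+\zeta\sum_{v\in W:\,d_v\ge3}d_v\,\frac{(d_v-2)\delta}{1+(d_v-2)\delta}.
\end{equation}
In particular $\zeta^2M_H\le pn_1=st$, which gives (a). If $\delta>0$, dividing~\eqref{eq:key} by $\delta$ gives (b). If $\delta=0$, then $H=\emptyset$ and $\xi_0=1$, and (b) is the inequality $h(1)\le n_1$ for the function~\eqref{eq:h}. Each summand in (b) is at least $d_v/2$, so (c) follows.
\end{proof}

\section{The Proof of Theorem~\ref{thm:light}}

We need three lemmas. The first proves the Molloy--Reed formula for the configuration multigraph with arbitrary degrees.

\begin{lemma}\label{lem:cm}
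There is a constant $\eta_0>0$ such that if $M^{-1/20}\le\eta\le\eta_0$, then with probability at least $1-\exp(-\eta^{11}M)$ the multigraph $G^*(\cD)$ satisfies $|L_1-\rho_0n|+L_2=O(\eta m)$.
\end{lemma}

\begin{lemma}\label{lem:simple}
\begin{enumerate}[(a)]
\item If $M_H\le n/4$, then $\sigma(\cD)\ge\exp(-M_H\log(2m)-\Delta^2)$.
\item If $M\le n/8$, then $\sigma(\cD)\ge\exp(-M(M+3)/n-O(1))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:compare}
There is a constant $c_0>0$ with the following property. Let $\epsilon=2M_H/n\le1/2$ and $0<\delta<1$. If $\epsilon(m/n+1/\delta)+e^{-\delta\Delta/2}\le c_0\delta^2$, then $|\rho-\rho_0|=O((\delta+\epsilon)m/n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
Suppose first that $M\le n/A$, so that $m\le2n$ and $A\ge M^\alpha$. Take $\eta=M^{-\alpha/12}$. By Lemmas~\ref{lem:cm} and~\ref{lem:simple}(b), the bound $|L_1-\rho_0n|+L_2=O(\eta n)$ fails in $G(\cD)$ with probability at most
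\[
\exp\big(-M^{1-11\alpha/12}+M^{1-\alpha}+O(1)\big)\le e^{-\sqrt M}.
\]
Lemma~\ref{lem:compare} with $\delta=A^{-1/4}$ gives $|\rho-\rho_0|=O(A^{-1/4})$.

Now suppose that $n/A<M\le nA$ and $M_H\le n/A^{24}$, so that $m\le2nA$. Take $\eta=A^{-2}$. Then $\eta^{11}M\ge n/A^{23}$, which is much larger than $M_H\log(2m)+\Delta^2$. By Lemmas~\ref{lem:cm} and~\ref{lem:simple}(a), we have $|L_1-\rho_0n|+L_2=O(n/A)$ in $G(\cD)$ with probability at least $1-e^{-\sqrt n}$. Lemma~\ref{lem:compare} with $\delta=A^{-2}$ gives $|\rho-\rho_0|=O(1/A)$.
\end{proof}

\subsection{The Details}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
If $n_1=0$, then $\rho=\rho_0=1$. Otherwise $|W|\ge3n/4>M_H$, so the equations have a solution. By~\eqref{eq:basic} and~\eqref{eq:sums}, $1-p\le M_H/|W|\le\epsilon$. For $z\le1-\delta$ we compare
\[
F'(z)-t^2z=\sum_{v\in W}\big(d_vq_{d_v}z^{d_v-1}-b_{d_v}z\big)\qquad\text{with}\qquad g'(z)-2mz=\sum_{v:\,d_v\ne2}\big(d_vz^{d_v-1}-d_vz\big).
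\]
For $v\in W$ of degree $k\ne2$, the two terms differ by at most $\epsilon k^2z^{k-1}+\epsilon k\le2\epsilon k/\delta$. The hubs contribute $-M_Hz+O(Me^{-\delta\Delta/2})$ to the second sum. The vertices of degree $2$ contribute $-n_2b_2(1-p)z$ to the first.

We claim that the last two contributions nearly agree. Since $2a_2=a_1^2-\sum_u x_u^2$ lies between $p(2-p)a_1^2$ and $a_1^2$, we have $2p\le b_2\le2/(2-p)$. Hence $b_2(1-p)=2-b_2+O(\epsilon^2)$. In the last identity of~\eqref{eq:sums}, the pairs of hubs contribute at most $X^2=t^2y^2\le8m\epsilon^2$. The vertices of $W$ of degree other than $2$ contribute at most $\epsilon M$. Thus
\[
n_2b_2(1-p)=M_H+O(\epsilon M+m\epsilon^2)=M_H+O(\epsilon Mm/n).
\]
So the two functions differ by $O(c_0\delta^2M)$. For small $c_0$, Lemma~\ref{lem:profile}(b) gives $|\xi-\xi_0|\le2\delta$. Finally, $|g(\xi)-g(\xi_0)|\le4m\delta$ and $|F(\xi)-g(\xi)|\le|H|+\sum_{v\in W}(1-q_{d_v})\le2M_H$.
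\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:simple}(a)]
Fix a pairing that gives a simple graph. At most $M_H$ of its pairs meet a hub, and all of these occur with probability at least $(2m)^{-M_H}$. At least $2m-2M_H\ge n/2$ half-edges remain, all at vertices of $W$. Apply~\eqref{eq:mckay} to them.
\end{proof}

The next lemma will also be used in Section~\ref{sec:heavy}.

\begin{lemma}\label{lem:small}
Let $(r_v)$ be nonnegative integers with even sum $\Lambda>0$, and let $U$ be a set of vertices of positive degree. Put $f(z)=\sum_{v\in U}z^{r_v}$, and let $\xi$ be the root of $(f,\Lambda)$. For an integer $K\ge1$, call a component of $G^*(r)$ \emph{small} if it lies in $U$ and has at most $K$ edges. Let $Y$ be the number of vertices in small components, and let $Y'$ be the sum of their degrees.
\begin{enumerate}[(a)]
\item Each of $Y,Y'$ deviates from its mean by $w$ or more with probability at most $2e^{-w^2/(32K^2\Lambda)}$.
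\item $\bE Y\le Kf_1+2K^2$.
\item If $\mu>0$, then $|\bE Y-f(\xi)|+|\bE Y'-\Lambda\xi^2|=O\big(K^2+\Lambda(\Lambda/\mu)^{1/2}K^{-1/4}\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
When two pairs exchange partners, at most two small components are destroyed and at most two are created. So (a) follows from~\eqref{eq:azuma} with $C=4K$.

Consider the branching process in which each individual draws one of the $\Lambda$ half-edges uniformly, with replacement. If that half-edge belongs to $w\in U$, the individual has $r_w-1$ children. Otherwise we declare the process infinite. Let $T$ be the total number of draws starting from one individual, and let $T_v$ be the number starting from $r_v$ individuals.

Explore the component of $v\in U$, stopping early if we leave $U$ or if the degrees of the discovered vertices sum to more than $2K$. This takes at most $K$ steps. We may use the draws as partners until a draw hits a discovered vertex, which has probability at most $2K/\Lambda$ at each step. Hence
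\[
\big|\bP[v\text{ is in a small component}]-\bP[T_v\le K]\big|\le2K^2/\Lambda .
\]
If $T_v\le K$, then one of the first $K$ draws hits a leaf in $U$. So $\bP[T_v\le K]\le Kf_1/\Lambda$. As $|U|\le\Lambda$, this proves (b).

We have $\bP[T<\infty]=\xi$. Put $\theta=1-K^{-1/2}$ and $\xi_\theta=\bE\theta^T\le\xi$. Then $\Lambda\xi_\theta=\theta f'(\xi_\theta)$, and Lemma~\ref{lem:profile}(a) gives
\[
\tfrac\mu2(\xi-\xi_\theta)^2\le f'(\xi_\theta)-\Lambda\xi_\theta\le\Lambda K^{-1/2}.
\]
Moreover $\xi_\theta^{r_v}-\theta^K\le\bP[T_v\le K]\le\xi^{r_v}$, and $\theta^K\le e^{-\sqrt K}$. Sum over $v\in U$, first with weight $1$ and then with weight $r_v$. Part (c) follows, since $f'\le\Lambda$ on $[0,1]$, $\xi f'(\xi)=\Lambda\xi^2$ and $\xi_\theta f'(\xi_\theta)\ge\Lambda\xi_\theta^2$.
\end{proof}

Let $\cK$ be the configuration multigraph on the vertices of degree other than $2$. Its profile $(\hat g,M)$, where $\hat g(z)=g(z)-n_2z^2$, has root $\xi_0$ and $\mu=M$.

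\begin{lemma}\label{lem:kernel}
Let $\eta$ be as in Lemma~\ref{lem:cm}, and let $\cC$ be a component of $\cK$ with the most edges. With probability $1-\exp(-\Omega(\eta^{10}M))$, the component $\cC$ has $(1-\xi_0^2)M/2+O(\eta M)$ edges and $n-n_2-\hat g(\xi_0)+O(\eta M)$ vertices, and every other component has $O(\eta M)$ edges.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:small} with $U=V(\cK)$, $K=\lceil\eta^{-4}\rceil$ and $w=\eta M$. With the required probability, the small components contain $\xi_0^2M/2+O(\eta M)$ edges and $\hat g(\xi_0)+O(\eta M)$ vertices. Since $K\le\eta M$, it suffices to find a component with at least $(1-\xi_0^2)M/2-O(\eta M)$ edges. We may assume that the interval $[\xi_0+\eta,1-\eta]$ is non-empty.

Give the half-edges independent uniform labels in $(0,1)$. At each step, select an unpaired half-edge by a rule that ignores the labels, choosing one at a partly paired vertex whenever possible. Pair it with the other unpaired half-edge of largest label. This produces a uniform pairing, and it completes the components one at a time.

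Let $P(z)$ be the number of unpaired half-edges after all steps in which the partner has label at least $z$. In the time variable $-\log z$, the process $P/2$ is a pure death process with rate $2j-1$ in state $j$. So $P(z)/2$ lies stochastically between $\mathrm{Bin}(M/2,z^2)$ and $1+\mathrm{Bin}(M/2-1,z^2)$. Hence $|P(z)-Mz^2|\le\eta^3M/10$, except with probability $\exp(-\Omega(\eta^6M))$.

Let $S(z)$ be the sum of the degrees of the vertices all of whose labels are below $z$. Then $\bE S(z)=z\hat g'(z)$. For $z\le1-\eta$ and $0<\lambda\le\eta/2$, summing over the vertices of $\cK$ gives
\[
\log\bE e^{\lambda(S(z)-\bE S(z))}\le\sum_vz^{d_v}(e^{\lambda d_v}-1-\lambda d_v)\le\frac{\lambda^2}2\sum_vd_v^2e^{-\eta d_v/2}\le\frac{\lambda^2M}\eta .
\]
Taking $\lambda=\eta^4/20$, we get $S(z)\le z\hat g'(z)+\eta^3M/10$, except with probability $\exp(-\eta^7M/400)$.

On $[\xi_0+\eta,1-\eta]$, Lemma~\ref{lem:profile}(a) gives $Mz^2-z\hat g'(z)\ge\eta^3M/2$. Apply the two estimates on a grid of mesh at most $\eta^3/20$ that includes the endpoints. Since $P$ and $S$ are non-decreasing, with the required probability $P(z)>S(z)$ on the whole interval.

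If a step whose partner has label $z$ completes a component, then every unpaired half-edge lies at a vertex counted by $S(z)$, so $P(z)\le S(z)$. Hence all steps whose partner has its label in the interval belong to one component. There are at least $(P(1-\eta)-P(\xi_0+\eta))/2=(1-\xi_0^2)M/2-O(\eta M)$ such steps.
\end{proof}

\subsection{Handling Vertices of Degree 2}

We can build $G^*(\cD)$ from $\cK$ by inserting the vertices of degree $2$ one at a time. Each new vertex subdivides an existing edge, in one of two orientations, or forms a loop on its own. Choosing uniformly among these options keeps the pairing uniform.

Let $J_1,\dots,J_{M/2}$ count the vertices inserted on the edges of $\cK$, and let $J_0$ count those on cycle components. These numbers are independent of $\cK$. They follow a P\'olya urn with initial weights $(1,2,\dots,2)$ for $(J_0,J_1,\dots,J_{M/2})$, in which each draw adds weight $2$.

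\begin{proof}[Proof of Lemma~\ref{lem:cm}]
Condition on $\cK$ satisfying Lemma~\ref{lem:kernel}. Split the components other than $\cC$ into $O(1/\eta)$ groups, each with $O(\eta M)$ edges. The share of the urn's weight held by a given set of colours is a martingale, and its $i$th increment is at most $2/(M+1+2i)$ in absolute value. By Azuma's inequality, the share ends within $\eta$ of its initial value, except with probability $2e^{-\eta^2M/4}$.

Apply this to $\cC$, to each group, and to the cycles. Then $\cC$ receives $(1-\xi_0^2)n_2+O(\eta m)$ vertices, so its final order is $\rho_0n+O(\eta m)$. Each group receives $O(\eta m)$ vertices, and so do the cycles. The total failure probability is at most $\exp(-\eta^{11}M)$ if $\eta_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:simple}(b)]
Let $\omega(j)=\binom{j-1/2}j$ and $\Omega_j=\binom{j+(M-1)/2}j$. Each vector $(J_0,\dots,J_{M/2})$ with sum $n_2$ has probability $\omega(J_0)/\Omega_{n_2}$.

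Suppose that $J_0\ge3$ and that $J_i\ge2$ for all $i\ge1$. Then $G^*(\cD)$ is simple if and only if its cycle components are. These form a $2$-regular configuration multigraph on $J_0$ vertices. The probability that this is simple is positive and tends to $e^{-3/4}$ as $J_0\to\infty$, so it is bounded away from $0$.

Subtracting $(3,2,\dots,2)$ maps the vectors under consideration bijectively onto all vectors with sum $n_2-M-3$. Since $\omega(j+3)\ge\frac5{16}\omega(j)$, their total probability is at least $\frac5{16}\Omega_{n_2-M-3}/\Omega_{n_2}$. Finally, $\Omega_{j-1}/\Omega_j=j/(j+\frac{M-1}2)\ge e^{-M/n}$ for $j\ge n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
For fixed $M$, the vector $(J_i/n)$ converges in distribution to $(Y_i)$. In particular, every $J_i$ tends to infinity in probability. So the probability that $G^*(\cD)$ is simple, given $\cK$ and $(J_i)$, tends to $e^{-3/4}$ in probability. Conditioning on simplicity therefore changes the joint law of $\cK$ and $(J_i)$ by $o(1)$ in total variation. After this conditioning, the cycle components form a uniform $2$-regular simple graph on $J_0$ vertices. The ranked cycle lengths of such a graph, divided by its order, converge to the Poisson--Dirichlet law with parameter $\frac12$~\cite{ABT}.
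\end{proof}

\section{The Proof of Theorem~\ref{thm:heavy}}\label{sec:heavy}

Throughout this section, $2m\le3nA$ and $|H|\le n^{0.8}A$. Put
\[
B=A^{29},\qquad s_0=\sqrt n/B .
\]
An \emph{extension} of $\cD$ is obtained by appending an even number of leaves, possibly none. For an extension we keep the values of $n$, $\Delta$ and $A$, and the set $H$, from $\cD$. Thus the system~\eqref{eq:s} and the function $N$ are unchanged, and Lemma~\ref{lem:leaves}(b) still applies. We write $F_k$ for the coefficients of $F$.

\begin{lemma}\label{lem:count}
Let $\cD'$ be an extension of $\cD$ with degree sum at most $5nA$. Suppose that its equations have a solution with $s\ge s_0$. Then, in $G(\cD')$, with probability at least $1-e^{-\sqrt n}$,
\[
\sum_k|f_k-F_k|\le n^{0.95}\qquad\text{and}\qquad|\Lambda-t^2|\le n^{0.95}.
\]
\end{lemma}

\begin{lemma}\label{lem:mono}
Passing to an extension does not decrease $\bE I$.
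\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
We will choose an integer $K$ with $A^{27}\le K\le\lceil A^{126}\rceil$, so that $K<\Delta$. Let $Y$ be the number of vertices in components with at most $K$ edges. Lemma~\ref{lem:merge} gives
\[
\bE Z=O\big(A^{25}(n^{0.8}A+nA/K)\big)=O(n/A).
\]
Since $|L_1-(n-Y)|+L_2=O(Z+K)$, it suffices to prove that
\begin{equation}\label{eq:goal}
\bE\,|Y-(1-\rho)n|=O(n/A).
\end{equation}

A component with at most $K$ edges contains no hub. So $Y$ counts the vertices in small components of the graph on $W$, in the sense of Lemma~\ref{lem:small}, with $U$ as in Section~\ref{sec:expose}. Let $\bar Y$ be the mean of this count in $G^*(r)$; it is a function of $\cH$. By Lemma~\ref{lem:small}(a) and~\eqref{eq:mckay},
\begin{equation}\label{eq:cond}
\bP\big[|Y-\bar Y|\ge n^{0.95}\,\big|\,\cH\big]\le e^{-\sqrt n}\qquad\text{whenever }\Lambda\ge n^{0.9}.
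\end{equation}

\medskip\noindent\textbf{Case 1:} $N(s_0)\le n_1$.

By Lemma~\ref{lem:solve}, the equations for $\cD$ have a solution with $s\ge s_0$. Take $K=\lceil A^{126}\rceil$, and condition on $\cH$ satisfying Lemma~\ref{lem:count} with $\cD'=\cD$. We have $F_1=n_1p=st\ge n/B^2$, and so $f_1\ge n/2B^2$. Hence both profiles $(F,t^2)$ and $(f,\Lambda)$ have $\mu\ge n/2B^2$, and $\Lambda\ge n^{0.9}$.

Let $\tilde\xi$ be the root of $(f,\Lambda)$, and put $\delta=A^{-2}$. On $[0,1-\delta]$, the functions $f'(z)-\Lambda z$ and $F'(z)-t^2z$ differ by at most $2n^{0.95}/\delta$. Lemma~\ref{lem:profile}(b) gives $|\tilde\xi-\xi|\le2\delta$. Therefore
\[
|f(\tilde\xi)-F(\xi)|\le n^{0.95}+2\delta t^2=O(n/A).
\]
By Lemma~\ref{lem:small}(c),
\[
|\bar Y-f(\tilde\xi)|=O\big(K^2+nA\cdot A^{1/2}B\cdot K^{-1/4}\big)=O(n/A).
\]
With~\eqref{eq:cond}, this proves~\eqref{eq:goal}.

\medskip\noindent\textbf{Case 2:} $N(s_0)>n_1$.

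Either $\rho=1$, or the equations have a solution with $s<s_0$. In the latter case Lemma~\ref{lem:zeta}(a) gives $(1-\rho)^2\le s_0\sqrt{2m}/M_H=O(A^{-4})$. So it suffices to show that $\bE Y=O(n/A)$. Take $K=\lceil A^{27}\rceil$.

By Lemma~\ref{lem:solve}(a), there is an $s\in[s_0,2s_0]$ for which $N(s)-n_1$ is a positive even integer. Let $\cD'$ be the extension with $N(s)$ leaves. Its equations have a solution with this value of $s$. By the bound on $N$ in the same lemma, its degree sum is at most $5nA$.

Whenever the conclusion of Lemma~\ref{lem:count} holds in $G(\cD')$, we have $f_1=(1+o(1))st$ and $\Lambda=(1+o(1))t^2$. Lemma~\ref{lem:leaves}(b) then gives $\bE[I\mid\cH]\le s^2$. Hence $\bE I=O(n/B^2)$ for $\cD'$. By Lemma~\ref{lem:mono}, the same bound holds for $\cD$.

Now Lemma~\ref{lem:leaves}(a) shows that $\bE f_1=O(nA^{1/2}/B)=O(n/A^{28})$ in $G(\cD)$. If $\Lambda<n^{0.9}$, then $Y<n^{0.9}$. Otherwise we use~\eqref{eq:cond} and the bound $\bar Y\le Kf_1+2K^2$ from Lemma~\ref{lem:small}(b). It follows that $\bE Y=O(n/A)$.
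\end{proof}

\subsection{The Details}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
In this proof $n_1$ and $W$ refer to $\cD'$. Define a product measure $\bQ$ on the possible edge sets $\cH$ as follows. Each $v\in W$ chooses its set of hub neighbours according to~\eqref{eq:S} with $k=d_v$. Each pair of hubs $u,w$ is joined with probability $\phi(x_ux_w)$. As before, $r_v$ is $d_v$ minus the number of hub neighbours of $v$. Let $\cG$ be the event that every hub $u$ has degree exactly $d_u$.

\medskip\noindent\emph{Step 1: $\bQ[\cG,\ \Lambda\ge n^{0.9}]\ge\exp(-n^{0.82})$.}

Expose all choices except those of the leaves. Let $\ell_u$ be $d_u$ minus the current degree of the hub $u$, and let $\ell_0=n_1-\sum_u\ell_u$. By~\eqref{eq:s}, $\ell_u$ has mean $sx_u$. So $\ell_0$ has mean $st\ge s^2\ge n^{0.99}$. Put $\kappa=s/a_1=s^2/n_1\ge n^{-0.006}$. By~\eqref{eq:sums}, $sx_u\ge\kappa d_u$.

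The current degree of $u$ is a sum of independent indicators with mean at most $(1-\kappa)d_u$. Hence $\operatorname{Var}\ell_u\le d_u$, and Chernoff's bound gives $\bQ[\ell_u<0]\le e^{-\kappa^2\Delta/3}$. The sum of the current degrees of all hubs is a sum of independent variables in $[0,\Delta]$, with mean at most $M_H$. Hence $\operatorname{Var}\ell_0\le\Delta M_H\le n^{1.21}$. It follows that
\[
\chi=\frac{(\ell_0-st)^2}{st}+\sum_{u\in H}\frac{(\ell_u-sx_u)^2}{sx_u}
\]
has mean at most $n^{0.22}+|H|/\kappa=o(n^{0.81})$. By the inequalities of Markov and Chebyshev, with probability at least $1/2$ we have $\chi\le n^{0.81}$, $\ell_0\ge st/2$, and $\ell_u\ge0$ for every $u$.

Each leaf now chooses the hub $u$ with probability $sx_u/n_1$, and no hub with probability $st/n_1$. A multinomial distribution with $n_1$ trials, $h$ cells and means $\lambda_i$ gives the counts $(\ell_i)$ probability at least $(n_1+1)^{-h}\exp(-\sum\ell_i\log(\ell_i/\lambda_i))$; see~\cite[Theorem 11.1.4]{CT}. Also $\sum\ell_i\log(\ell_i/\lambda_i)\le\sum(\ell_i-\lambda_i)^2/\lambda_i$. So the leaves supply exactly the missing degrees with probability at least $(n_1+1)^{-|H|-1}e^{-\chi}$. In that event $\cG$ holds and $\Lambda\ge\ell_0\ge n^{0.9}$. This completes Step~1.

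\medskip\noindent\emph{Step 2: $\bQ[\Lambda=j]\le e^{-\Phi(j)}$, where $\Phi(j)=j\log(j/t^2)-j+t^2\ge0$.}

Since $\partial\log a_k/\partial t=\nu_k$ is non-increasing in $t$, the function $\log a_k$ is concave in $t$. So, for $\theta>0$,
\[
\bE_\bQ\,\theta^\Lambda=\prod_{v\in W}\frac{a_{d_v}(\theta t,x)}{a_{d_v}(t,x)}\le\exp\Big((\theta-1)\sum_{v\in W}b_{d_v}\Big)=e^{(\theta-1)t^2}.
\]
Take $\theta=j/t^2$, or let $\theta\to0$ if $j=0$.

\medskip\noindent\emph{Step 3: changing measure.}

On $\cG$, the weight $\bQ[\cH]$ is proportional to $t^\Lambda/\prod_v r_v!$, because each $x_u$ occurs to the fixed power $d_u$. The number of graphs with a given $\cH$ is $\sigma(r)(\Lambda-1)!!/\prod_v r_v!$. So the law of $\cH$ in $G(\cD')$ is supported on $\cG$, and there it is proportional to
\[
\bQ[\cH]\,\sigma(r)\,(\Lambda-1)!!\,t^{-\Lambda}.
\]
By Stirling's formula, for even $j\ge0$,
\[
e^{(\Phi(j)-t^2)/2}\le(j-1)!!\,t^{-j}\le\sqrt2\,e^{(\Phi(j)-t^2)/2}.
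\]
By Step~1 and~\eqref{eq:mckay}, the normalising constant is at least $\exp(-t^2/2-n^{0.82}-\Delta^2)$. Step~2 gives $\bE_\bQ e^{\Phi(\Lambda)}\le5nA+1$. So, for any event $\cE$ determined by $\cH$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:transfer}
\bP[\cE]\le\sqrt2\,e^{n^{0.82}+\Delta^2}\,\bE_\bQ\big[\mathbf 1_\cE\,e^{\Phi(\Lambda)/2}\big]\le e^{n^{0.83}}\,\bQ[\cE]^{1/2}.
\end{equation}

Let $\cE$ be the event that the conclusion of the lemma fails. Since $\Phi(j)\ge(j-t^2)^2/(10nA)$ for $j\le5nA$, Step~2 gives
\[
\bQ\big[|\Lambda-t^2|>n^{0.95}\big]\le(5nA+1)\,e^{-n^{0.9}/10A}.
\]
Under $\bQ$, for each choice of signs, $\sum_k\pm(f_k-F_k)$ is a sum of at most $5nA$ independent centred variables, each with range $1$. Hoeffding's inequality gives
\[
\bQ\Big[\sum_k|f_k-F_k|>n^{0.95}\Big]\le2^\Delta e^{-2n^{0.9}/5A}.
\]
Thus $\bQ[\cE]\le\exp(-n^{0.89})$, and the lemma follows from~\eqref{eq:transfer}.
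\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
It suffices to append two leaves. Let $V'$ be the set of non-leaves. Consider the simple graphs $G'$ on $V'$ for which $\ell_v=d_v-\deg_{G'}(v)\ge0$ for all $v$. For $k\in\mathbb Z$, let $c_k$ be the sum of $\prod_v1/\ell_v!$ over those $G'$ with $\sum_v\ell_v=n_1-2k$.

For $k\ge0$, exactly $n_1!\,c_k/(2^kk!)$ graphs with degree sequence $\cD$ have $I=k$. After two leaves are appended, the corresponding number is $(n_1+2)!\,c_{k-1}/(2^kk!)$. If $(c_k)$ is log-concave with no internal zeros, the second distribution dominates the first in the likelihood ratio order, and the lemma follows. By Newton's inequalities, it is therefore enough to show that
\[
\Psi(z)=\sum_{G'}z^{e(G')}\prod_{v\in V'}\frac{d_v!}{\ell_v!}
\]
has only real zeros. Indeed, its coefficients are proportional to the $c_k$, up to a shift of index.

Build a weighted graph with $d_v$ copies of each $v\in V'$, and with a \emph{connector} $[u,v]$ for each ordered pair of distinct vertices of $V'$. Join $[u,v]$ to $[v,u]$ with weight $\lambda^2$, and to every copy of $u$ with weight $\lambda$. A matching that covers $j$ connectors has weight $\lambda^j$.

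A matching that covers all connectors defines a graph $G'$, whose edges are the pairs $uv$ for which $[u,v]$ is not matched to $[v,u]$. Each $G'$ arises from $\prod_v d_v!/\ell_v!$ such matchings, all of size $\binom{|V'|}2+e(G')$. So the matching polynomial, divided by $\lambda^{|V'|(|V'|-1)}$, tends to $z^{\binom{|V'|}2}\Psi(z)$ as $\lambda\to\infty$. By the Heilmann--Lieb theorem and Hurwitz's theorem, $\Psi$ has only real zeros.
\end{proof}

\section{The Proof of Theorem~\ref{thm:sharp}}

We use $\zeta$ and $\delta=1-\zeta$ from Lemma~\ref{lem:zeta}.

\subsection{The Lower Bound}

Since $R\le M+2$, we may assume that $\rho<1$. So $n_1\ge1$ and the equations have a solution. If $\sum_v d_v(d_v-2)\le0$, then $R=d_n\le\sqrt M+2$, and there is nothing to prove. Otherwise put $J=d_{j_\cD}-2\ge1$.

Give each half-edge at a vertex of degree $d\ge3$ the \emph{value} $d-2$. Take these half-edges in the order of their vertices until their total value is exactly $n_1$, allowing a fraction of the last one. Let $M'$ be the amount taken, and let $R'=M-n_1-M'$ be the amount left. The half-edges taken have value at most $J$, and those left have value at least $J$. Hence
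\[
M'\ge n_1/J,\qquad R'\ge R-\min\{J+2,\,n_1/J\}\ge R-\sqrt M-2 .
\]
Lemma~\ref{lem:zeta}(b) gives $n_1(1+J\delta)\ge\zeta(n_1+R'J)$. Rearranging,
\[
\zeta R'\le\delta(n_1+n_1/J)\le\delta(M-R').
\]
Thus $\rho\ge\delta\ge R'/M$, which proves (a).

\subsection{The Upper Bounds}

Call a vertex $v$ \emph{late} if $d_v\ge3$ and either $v\ge j_\cD$ or $v\in H$. Let $\eps M$ be the sum of the degrees of the late vertices. The hubs before $j_\cD$ have total degree at most $n_1/(\Delta-2)$, so $\eps\le R/M+1/(\Delta-2)$. It therefore suffices to prove that
\begin{equation}\label{eq:upper}
\rho\le\sqrt{8\eps}+2/\Delta\quad\text{if }\eps\le1/8,\qquad\qquad\rho\le\Gamma(\eps)+2/\Delta\quad\text{if }\eps\le1/11 .
\end{equation}

Assume that $\eps\le1/8$. Let $E\subseteq W$ be the set of vertices that are not late. Put $D_E=\sum_{v\in E}d_v=2m-\eps M$ and $\theta=M/2m\le1$. Since $\sum_{v\in E}d_v(d_v-2)\le0$, we have
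\[
n_1\ge\frac{(1-\eps)M}2\qquad\text{and}\qquad\sum_{v\in E}(d_v-2)\le-\frac{2n_1}3 .
\]
So $2m-2n\le\eps M-(1-\eps)M/3$, that is,
\begin{equation}\label{eq:nm}
n/m\ge1+\theta(1-4\eps)/3 .
\end{equation}
Also $M_H\le\eps M<n_1\le|W|$, so the equations have a solution.

Let $e=\sum_{v\in E}(d_v-b_{d_v})\le M_H$. By~\eqref{eq:basic}, Jensen's inequality and $\sum_{v\in E}d_v^2\le2D_E$,
\[
e\ge\sum_{v\in E}\frac{d_vy}{1+d_vy}\ge\frac{yD_E}{1+2y}.
\]
As $e\le\eps M$, this implies $y\le\eps\theta/(1-3\eps)$. Put $\kappa=1+3y/2$. From $a_1=(1+y)t$ and $t^2\le D_E-e+(\eps M-M_H)$ we obtain
\[
a_1^2-D_E\le(1+3y+y^2)e+(1+y)^2(\eps M-M_H)\le\kappa^2\eps M .
\]
On the other hand, $q_k\ge p^k$ gives $a_1^2\zeta=F'(\xi)/p\ge\sum_{v\in E}d_v\zeta^{d_v-1}$. Therefore
\[
\kappa^2\eps M\zeta\ge\sum_{v\in E}d_v(\zeta^{d_v-1}-\zeta)=\delta\Big(n_1-\sum_{v\in E:\,d_v\ge3}d_v(\zeta+\dots+\zeta^{d_v-2})\Big)\ge\delta^2n_1 .
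\]

Write $\zeta=e^{-u}$, and define $u_0\ge0$ by $\cosh u_0=1/(1-\eps)$. The last display gives
\[
\cosh u-1=\frac{\delta^2}{2\zeta}\le\kappa^2(\cosh u_0-1)\le\cosh(\kappa u_0)-1,
\]
so $u\le\kappa u_0$. By Jensen's inequality, $F(\xi)\ge\sum_{v\in W}\zeta^{d_v}\ge n\zeta^{2m/n}-|H|$. Since $m\le n$, we have $|H|\le2n/\Delta$. Hence
\[
\rho\le1-\exp(-2u_0\kappa m/n)+2/\Delta .
\]
Put $\tau=\tanh u_0=\sqrt{2\eps-\eps^2}$, so that $1-e^{-2u_0}=2\tau/(1+\tau)=\Gamma(\eps)$.

If $\eps\le1/11$, then $\kappa\le1+\frac{3\eps\theta}{2(1-3\eps)}\le n/m$ by~\eqref{eq:nm}. This gives the second bound in~\eqref{eq:upper}. For all $\eps\le1/8$ we have $\kappa\le1+12\eps/5\le1+\tau$. Hence $1-e^{-2\kappa u_0}\le\kappa\Gamma(\eps)\le2\tau\le\sqrt{8\eps}$, which gives the first.

\subsection{Extremal Sequences}

Fix $\eps\in(0,1)$. Neither example below has hubs, so $\rho=\rho_0$.

First take leaves together with vertices of degree $\lfloor\log n\rfloor$, the latter having total degree $(\eps+o(1))M$. Then $R/M\to\eps$. For fixed $z<1$ we have $(g'(z)-2mz)/M\to1-\eps-z$. So $\xi_0\to1-\eps$ and $\rho\to\eps$.

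Next take $M\sim\sqrt n$ and $n_1=3n_3$. Include vertices of degree $\lfloor\log n\rfloor$ with total degree $(\eps+o(1))M$, and give all remaining vertices degree $2$. Again $R/M\to\eps$. Now $(g'(z)-2mz)/M\to\frac12(1-\eps)(1-z)^2-\eps z$. So $\xi_0\to e^{-u_0}$, where $\cosh u_0=1/(1-\eps)$, and $\rho\to1-e^{-2u_0}=\Gamma(\eps)$. This completes the proof of Theorem~\ref{thm:sharp}.\qed

\section{Applications of Theorem~\ref{thm:main}}

The Molloy--Reed formula needs no convergence assumption, provided that the hubs meet few edges.

\begin{corollary}
If $M\to\infty$ and $M_H=o(n)$, then $L_1/n-\rho_0\to0$ in probability.
\end{corollary}
\begin{proof}
We show that $\rho-\rho_0\to0$, passing to subsequences. If $m/n$ is bounded, apply Lemma~\ref{lem:compare} with $\delta=\max\{\epsilon^{1/4},\Delta^{-1/2}\}$. If $m/n\to\infty$, then $\rho\to1$ by Lemma~\ref{lem:zeta}(c). Also $1-\rho_0\le\xi_0\le n_1/(M-n_1)\to0$, because the function~\eqref{eq:h} is at least $(M-n_1)z$.
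\end{proof}

This covers the hypotheses of~\cite{BR,JL,MR98}, as well as sequences in which almost all degrees are $2$.

Finally, we return to the example from the introduction. Take $n_1$ leaves and $h$ hubs of a common degree $d$, where $hd<n_1$, $hd/n_1\to1$ and $h^2/n_1\to\beta\in(0,\infty)$. By Lemma~\ref{lem:solve}, the equations have a unique solution, and by symmetry all $x_u$ have a common value $x$. Equation~\eqref{eq:t} says that $t^2=n_1p$. So $F(z)=t^2z$, $\xi=1$ and $\rho=1-p+o(1)$. From $hx=t(1-p)/p$ we get $x^2=n_1(1-p)^2/(ph^2)$. Equation~\eqref{eq:x} reads
\[
\frac{hd}{n_1}=1-p+\frac{h(h-1)}{n_1}\cdot\frac{x^2}{1+x^2}.
\]
Thus $L_1/n$ converges in probability to the unique $\rho\in(0,1)$ with
\[
1-\rho=\frac{\beta\rho^2}{\beta(1-\rho)+\rho^2}.
\]
For $\beta=1$ this is the cubic from the introduction. As $\beta$ varies, $\rho$ takes every value in $(1/2,1)$. All these sequences have the same limiting degree distribution and the same limiting average degree, and all have $\rho_0\to1/2$.

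\end{document}
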